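\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\er}{\mathbb R}
\newcommand{\Dd}{\mathcal D}
\newcommand{\Tt}{\mathcal T}
\newcommand{\Ll}{\mathcal L}
\newcommand{\Yy}{\mathcal Y}
\newcommand{\Rr}{\mathcal R}
\newcommand{\Oo}{\mathcal O}
\newcommand{\Cc}{\mathcal C}
\newcommand{\BB}{\mathbb B}
\newcommand{\nd}{n_{\mathcal D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\Hd}{$(H_{\Dd})$}
\newcommand{\Hai}{$(H_0)$-$(i)$}
\newcommand{\Haii}{$(H_0)$-$(ii)$}
\newcommand{\Hbi}{$(H_1)$-$(i)$}
\newcommand{\Hbii}{$(H_1)$-$(ii)$}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

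\title{Global solutions to the Vlasov-Poisson-Landau-Fermi-Dirac system\\ with specular boundary condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the three-dimensional Vlasov-Poisson system with Coulomb collisions of Landau-Fermi-Dirac type has global classical solutions for initial data of arbitrary size. The force may be repulsive or attractive. The gas occupies either the whole space or a smooth bounded domain, not necessarily convex, with specular reflection at the wall. In a bounded domain, the solution is unique if the datum is regular and lies above a Maxwellian. For the Vlasov-Poisson-Landau system without exclusion principle, we obtain local well-posedness for large data in such domains, and we show that the solution persists as long as it is bounded. The proofs rest on comparison with barriers that are compatible with the reflection, an idea taken from work of Bossy and Jabir. The main new ingredient is a correction of the upper barrier which absorbs the self-consistent force.
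\end{abstract}

\section{Introduction}

This paper concerns the solvability, for all times and for large data, of the system
\begin{equation}\label{eq:main}
\left\{
\begin{aligned}
&\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=\mathcal Q(f)&&\mbox{on }(0,\infty)\times\Dd\times\er^3,\\
&E=-\nabla_x\phi,\quad \phi(t,x)=\kappa\int_\Dd G(x,y)\rho(t,y)\,dy,&&\rho=\int_{\er^3}f\,dv,\\
&f(0,x,v)=f_0(x,v)&&\mbox{on }\Dd\times\er^3.
\end{aligned}\right.
\end{equation}
Here $\Dd$ is a domain of $\er^3$ and $G$ is a Green function of $-\triangle$. The constant $\kappa\in\er$ is positive for a plasma and negative for a gravitating gas. For a given $\eps\geq0$, the collision operator is
\begin{equation}\label{eq:Q}
\mathcal Q(f)=\nabla_v\cdot\big(A[F(f)]\nabla_vf-b[f]F(f)\big),\qquad F(f):=f(1-\eps f),
\end{equation}
where, with convolutions in the velocity variable,
\[
A[h]=a*h,\qquad a(z)=\frac1{8\pi|z|}\Big(I-\frac{z\otimes z}{|z|^2}\Big),\qquad b[h]=\nabla_v\cdot A[h]=-\frac{z}{4\pi|z|^3}*h.
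\]
For $\eps=0$, this is the Landau operator with Coulomb potential. For $\eps>0$, it is the Landau-Fermi-Dirac operator, and $f$ is subject to the exclusion principle $0\le f\le1/\eps$. At the wall, with outward unit normal $\nd$, we impose the specular boundary condition
\begin{equation}\label{eq:spec}
f(t,x,v)=f(t,x,\Rr_xv),\qquad \Rr_xv:=v-2(v\cdot\nd(x))\nd(x),\qquad x\in\partial\Dd.
\end{equation}
We look for solutions in the following sense.

\begin{definition}\label{def:classical}
A classical solution on $(0,T^*)$ is a continuous function $f\geq0$ on $(0,T^*)\times\overline\Dd\times\er^3$, with $\eps f\le1$, such that:
\begin{enumerate}
\item for all $k\geq0$ and $T<T^*$, $\|(1+|v|)^kf(t)\|_{L^\infty}$ and $\|f(t)\|_{L^1}$ are bounded on $(0,T]$;
\item $(\partial_t+v\cdot\nabla_x)f$, $\nabla_vf$ and $\nabla_v^2f$ are continuous on $(0,T^*)\times\Dd\times\er^3$;
\item the equation in \eqref{eq:main} and the condition \eqref{eq:spec} hold pointwise, and $f(t)\to f_0$ in the sense of distributions as $t\to0$.
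\end{enumerate}
\end{definition}

With $\eps>0$, system \eqref{eq:main} describes a gas of electrons in which both effects of the Coulomb force are retained, the mean field and the grazing collisions. It is also used for the coarse-grained relaxation of plasmas and stellar systems (see Kadomtsev and Pogutse \cite{KP}, Chavanis \cite{Cha}).

Each of the two effects has its own large data theory. Without collisions, global classical solutions in $\er^3$ are due to Pfaffelmoser \cite{Pfa}, Schaeffer \cite{Sch} and Lions and Perthame \cite{LP91}; see \cite{Wang} for a recent uniform bound on the velocities. Hwang and Vel\'azquez \cite{HV} treated convex domains with specular reflection. Bouchut \cite{Bo93} added a linear Fokker-Planck operator, and Wu \cite{Wu} studied the propagation of moments in the presence of velocity diffusion and of specular reflection. Without the field, smooth spatially homogeneous solutions to the Landau-Fermi-Dirac equation were constructed in \cite{GGZ}. The work closest to ours is that of Golding and Henderson \cite{GH26}, who obtained global classical solutions to the inhomogeneous equation, with neither field nor wall.

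When a field or a wall is added to a Landau operator, the global theory of regular solutions is, as far as we know, perturbative. For $\eps=0$ and data close to a Maxwellian, we refer to Guo \cite{Guo} on the torus, to \cite{GHJO,DGY,CM} for bounded domains without field, and to Dong, Guo and Ouyang \cite{DGO} for the full system with specular reflection. For $\eps=0$ and large data, with neither field nor wall, local solutions and continuation criteria are given in \cite{HST19,HST20,GH25}.

The main obstacle in \eqref{eq:main} is the control of large velocities. Suppose that $f$ is bounded and essentially supported in $\{|v|\le R(t)\}$. The diffusion matrix in \eqref{eq:Q} is then of order $R^2$ and the drift is of order $R$. This suggests $R'\le CR$, which is why the equation without field has global solutions. The conservation of energy, however, only gives $|E|\le CR^{4/3}$. The arguments of \cite{Pfa,Sch,LP91} improve on this exponent by comparing trajectories with straight lines. Here the trajectories undergo a diffusion whose strength grows with $R$, and they bounce on a wall of arbitrary shape.

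Our starting point is the method of Bossy and Jabir \cite{BJ}. They enclose the solution to a nonlinear kinetic equation with bounded drift between a sub-solution and a super-solution depending only on $(t,|v|)$. Such barriers satisfy \eqref{eq:spec} in every domain and require no regularity of the coefficients in $x$. They keep the nonlinear coefficients under control, and uniqueness follows from an estimate in a weighted $L^2$ space. We use the lower barrier in the same way, to keep \eqref{eq:Q} elliptic. A radial upper barrier only gives $R'\le CR^{4/3}$, so we subtract from the speed a corrector $\Psi(t,x,v)$ built from the solution. This corrector is bounded by $1$, it does not decrease at reflections, and it satisfies
\[
(\partial_t+v\cdot\nabla_x)\Psi\geq2|E|-C(R+|v|).
\]
This restores the inequality $R'\le CR$, without any study of the trajectories.

\subsection{Main results}

We denote by \Hd\ the hypothesis on the domain, by $(H_0)$ the hypotheses used for existence, and by $(H_1)$ the additional ones used for well-posedness.
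\begin{description}
\item[\Hd] Either $\Dd$ is a bounded connected open set with $C^3$ boundary, and $G$ is its Dirichlet Green function or the Newton kernel $1/(4\pi|x-y|)$; or $\Dd=\er^3$ and $G$ is the Newton kernel.
\item[\Hai] $f_0\geq0$, $\eps f_0\le1$, $(1+|v|^2)f_0\in L^1(\Dd\times\er^3)$, and $(1+|v|)^kf_0$ is bounded for every $k$.
\item[\Haii] $F(f_0)$ is bounded below by a positive constant on some ball of $\Dd\times\er^3$.
\item[\Hbi] $f_0(x,v)\geq\exp\{-\lambda_0(1+|v|^2)\}$ for some $\lambda_0>0$.
\item[\Hbii] $f_0$ satisfies \eqref{eq:spec}, and $(1+|v|)^k(|\nabla_xf_0|+|\nabla_vf_0|+|\nabla_v^2f_0|)$ is bounded for every $k$.
\end{description}
Any continuous $f_0\not\equiv0$ satisfying \Hai\ also satisfies \Haii. Under \Hd, $G$ is symmetric and
\begin{equation}\label{eq:G}
|G(x,y)|\le C_G|x-y|^{-1},\qquad|\nabla_xG(x,y)|\le C_G|x-y|^{-2}
\end{equation}
(see Gr\"uter and Widman \cite{GW} for the Dirichlet case).

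\begin{theorem}\label{thm:global}
Let $\eps>0$ and $\kappa\in\er$. Under \Hd\ and $(H_0)$, the problem \eqref{eq:main}-\eqref{eq:spec} has a classical solution on $(0,\infty)$. It satisfies
\[
\|\rho(t)\|_{L^\infty}+\|E(t)\|_{L^\infty}\le Ce^{Ct}\qquad\mbox{for all }t>0.
\]
If $f_0$ is continuous, then $f(t)\to f_0$ locally uniformly on $\Dd\times\er^3$ as $t\to0$.
\end{theorem}

Uniqueness holds in a class of weak solutions. For bounded $\Dd$, a \emph{weak solution on $[0,T]$} is a function $f\geq0$ with $\eps f\le1$ and with the following properties. The function $(1+|v|)^kf$ is bounded for every $k$, and $\nabla_vf$ is square integrable on $(0,T)\times\Dd\times\{|v|\le L\}$ for every $L$. The equation holds in the sense of distributions, and the initial and boundary conditions hold for the traces given by Lemma \ref{lem:trace}.

\begin{theorem}\label{thm:wp}
Let $\eps\geq0$ and $\kappa\in\er$. Assume \Hd\ with $\Dd$ bounded, \Hai\ and \Hbi. There exist $T^*\in(0,\infty]$ and a classical solution $f$ on $(0,T^*)$ which conserves mass and energy, and which is a weak solution on $[0,T]$ for all $T<T^*$. Moreover:
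\begin{description}
\item[$(a)$] if $\eps>0$, then $T^*=\infty$;
\item[$(b)$] if $\eps=0$ and $T^*<\infty$, then $\|f(t)\|_{L^\infty}\geq(T^*-t)^{-1}$ for all $t\in[0,T^*)$;
\item[$(c)$] under \Hbii, $f$ is the only weak solution on $[0,T]$, for all $T<T^*$.
\end{description}
\end{theorem}

In particular, solutions to the Vlasov-Poisson-Landau system live at least for the time $1/\|f_0\|_{L^\infty}$, whatever the domain and the value of $\kappa$. We do not prove global existence for $\eps=0$. We also leave open the uniqueness for data with vacuum, which includes the case $\Dd=\er^3$.

Section \ref{sec:linear} contains the comparison principle and the well-posedness of the linear equation. In Section \ref{sec:bounds}, we construct the corrected barrier and deduce the existence of weak solutions. In Section \ref{sec:wp}, we show that these solutions are classical, we remove the lower bound on the data, and we prove uniqueness. The Appendix states the results that we quote and contains two technical proofs.

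\subsection{Notation}

We write $\jap v=(1+|v|^2)^{1/2}$ and $\Tt=\partial_t+v\cdot\nabla_x$. The ball of $\er^3$ with center $x$ and radius $r$ is $\BB_r(x)$, and $\BB_r=\BB_r(0)$. We fix a smooth radial function $\eta:\er^3\to[0,1]$, equal to $1$ on $\BB_1$ and supported in $\BB_2$. A function is \emph{rapidly decreasing} if its product with $\jap v^k$ is bounded for every $k$.

Except in Subsection \ref{sec:construction}, $\Dd$ is bounded. We fix a $C^1$ vector field $\nu$ on $\overline\Dd$ with $|\nu|\le1$ and $\nu=\nd$ on $\partial\Dd$, and we set
\[
Q_T=(0,T)\times\Dd\times\er^3,\qquad\Sigma_T=(0,T)\times\partial\Dd\times\er^3,\qquad\Sigma_T^\pm=\Sigma_T\cap\{\pm v\cdot\nd(x)>0\}.
\]
The space $L^p_{\rm b}$ consists of the functions whose restriction to $\{|v|\le L\}$ is in $L^p$ for every $L$. Finally,
\[
\Yy_T=\big\{g\in L^\infty_{\rm b}(Q_T)\ ;\ \nabla_vg\in L^2_{\rm b}(Q_T),\ \Tt g=\nabla_v\cdot H+S\mbox{ for some }H,S\in L^2_{\rm b}(Q_T)\big\}.
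\]

\section{Preliminaries: the linear equation with specular reflection}\label{sec:linear}

\subsection{Traces and comparison principle}

The following lemma is a variant of the trace theorems of Mischler \cite{Mis}. It is proved in Appendix \ref{app:trace}.

\begin{lemma}\label{lem:trace}
Let $g\in\Yy_T$, with $\Tt g=\nabla_v\cdot H+S$. Then $g\in C([0,T];L^2_{\rm b}(\Dd\times\er^3))$, and $g$ has a trace $\gamma g\in L^\infty_{\rm b}(\Sigma_T)$ such that
\begin{equation}\label{eq:green}
\begin{aligned}
&\Big[\iint\beta(g)\psi\,dx\,dv\Big]_s^t+\int_s^t\!\!\int_{\partial\Dd\times\er^3}(v\cdot\nd)\,\beta(\gamma g)\,\psi\\
&\qquad=\int_s^t\!\!\iint\Big(\beta(g)\Tt\psi-H\cdot\nabla_v\big(\beta'(g)\psi\big)+S\beta'(g)\psi\Big)
\end{aligned}
\end{equation}
for $0\le s\le t\le T$, for all $\beta\in C^1(\er)$ with Lipschitz derivative, and for all Lipschitz $\psi$ vanishing for large $|v|$. The trace inherits the bounds on $g$ which do not depend on $x$.
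\end{lemma}

\begin{remark}\label{rem:spec}
Call $\psi$ specular if it satisfies \eqref{eq:spec}. Then $\gamma g$ is specular if and only if the boundary term in \eqref{eq:green}, with $\beta(s)=s$, vanishes for all specular $\psi$. To see this, take for $\psi$ a Lipschitz extension of $\psi_0(t,x,v)+\psi_0(t,x,\Rr_xv)$, with $\psi_0$ arbitrary on $\Sigma_T$. The specular condition is therefore preserved under weak limits in $\Yy_T$.
\end{remark}

We consider operators of the form
\[
\Ll g=\Tt g+E\cdot\nabla_vg-\nabla_v\cdot(A\nabla_vg)+B\cdot\nabla_vg,
\]
where $E=E(t,x)$, the vector $B=B(t,x,v)$ and the symmetric matrix $A=A(t,x,v)\geq0$ are measurable. We use two sets of conditions:
\begin{gather}
|E|+|A|+|\nabla_v\cdot A|+|B|\le K,\label{eq:K}\\
A\geq c\jap v^{-3}I,\qquad|B|\le C\jap v^{-2}\qquad\mbox{for some }c,C>0.\label{eq:ell}
\end{gather}

\begin{lemma}[Comparison]\label{lem:comp}
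Assume \eqref{eq:K} and \eqref{eq:ell}. Let $g\in\Yy_T$ be such that $g^+\in L^2(Q_T)$, $\Ll g\in L^2_{\rm b}(Q_T)$ and
\[
\Ll g\le Cg\ \mbox{ on }\{g>0\},\qquad g(0)\le0,\qquad\gamma g(t,x,v)\le\gamma g(t,x,\Rr_xv)\ \mbox{ on }\Sigma^-_T.
\]
Then $g\le0$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:green} with $\beta(s)=(s^+)^2$ and $\psi=\theta^2$, where $\theta=\eta(v/m)$. Since $\theta$ is radial, the boundary term is nonnegative. The diffusion contributes at most $-\int\theta^2A\nabla_vg^+\cdot\nabla_vg^++C\int(g^+)^2$, and the field contributes $\int(g^+)^2E\cdot\nabla_v\theta^2$. By \eqref{eq:ell},
\begin{equation}\label{eq:drift}
2g^+|B\cdot\nabla_vg|\le A\nabla_vg^+\cdot\nabla_vg^++C(g^+)^2.
\end{equation}
Hence $\|\theta g^+(t)\|^2_{L^2}\le C\int_0^t\|g^+(s)\|^2_{L^2}\,ds$, uniformly in $m\geq1$. We let $m\to\infty$ and apply Gronwall's Lemma.
\end{proof}

Functions of $(t,|v|)$ satisfy the boundary condition of Lemma \ref{lem:comp} with equality. Under \eqref{eq:K} alone, a direct computation gives, for all $k,\lambda>0$,
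\begin{align}
&\Ll\big(e^{\Lambda t}\jap v^{-k}\big)\geq(\Lambda-C_kK)\,e^{\Lambda t}\jap v^{-k},\label{eq:super}\\
&\Ll\big(\exp\{-\lambda e^{\Lambda t}\jap v^2\}\big)\le0\qquad\mbox{if }\Lambda\geq C_0K,\label{eq:sub}
\end{align}
where $C_0$ is an absolute constant. In \eqref{eq:sub}, the term which is quadratic in $\lambda$ is nonpositive because $A\geq0$.

\subsection{Well-posedness of the linear problem}

\begin{lemma}\label{lem:linear}
Assume \eqref{eq:K} and \eqref{eq:ell}. Let $q\geq0$ be bounded, and let $|S|+|f_0|\le C\jap v^{-6}$. There exists a unique $f\in\Yy_T\cap L^2(Q_T)$ with specular trace such that $\Ll f+qf=S$ and $f(0)=f_0$. The norm $\|\jap v^{-3/2}\nabla_vf\|_{L^2(Q_T)}$ is bounded in terms of $T$, $\Dd$ and the constants in these assumptions.
\end{lemma}

\begin{proof}
Uniqueness follows from Lemma \ref{lem:comp}. Let $V_m$ be the closed subspace of $H^1(\Dd\times\BB_m)$ made of the functions which vanish on $\Dd\times\partial\BB_m$ and whose trace on $\partial\Dd\times\BB_m$ is specular. For $g,\psi\in V_m$, we have $\iint(v\cdot\nabla_xg)\psi=-\iint g\,v\cdot\nabla_x\psi$. The bilinear form
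\[
\iint\Big(\tfrac1m\nabla_xg\cdot\nabla_x\psi+A\nabla_vg\cdot\nabla_v\psi+\big(v\cdot\nabla_xg+(E+B)\cdot\nabla_vg+qg\big)\psi\Big)
\]
is bounded on $V_m$, and is coercive after the addition of a multiple of the $L^2$ product. By Lions' theorem on variational parabolic equations \cite[Chapter 3]{LM}, the corresponding problem with data $(S,f_0)$ has a solution $f_m\in L^2(0,T;V_m)\cap C([0,T];L^2)$.

Testing with $f_m$ and arguing as in \eqref{eq:drift}, we bound $m^{-1/2}\nabla_xf_m$ and $\jap v^{-3/2}\nabla_vf_m$ in $L^2$, uniformly in $m$. By \eqref{eq:super}, we can choose $P=C'e^{\Lambda t}\jap v^{-6}$ such that $\Ll P\geq|S|$ and $P(0)\geq|f_0|$. As $P$ is positive, radial and independent of $x$, the functions $(\pm f_m-P)^+$ belong to $L^2(0,T;V_m)$. Testing with them gives $|f_m|\le P$. Any weak limit of $(f_m)$ is then a solution, by Remark \ref{rem:spec}.
\end{proof}

\subsection{On the coefficients of the nonlinear equation}

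If $0\le h\le M$ on $\er^3$ and $\rho=\int h$, then, for every $v\in\er^3$,
\begin{equation}\label{eq:interp}
|A[h]|\le CM^{1/3}\rho^{2/3},\qquad|b[h]|\le CM^{2/3}\rho^{1/3},\qquad\rho^{5/3}\le CM^{2/3}\int|v-w|^2h(w)\,dw.
\end{equation}
For a function $\rho\geq0$ of the position, extended by zero outside $\Dd$,
\begin{equation}\label{eq:field}
\big\||x|^{-2}*\rho\big\|_{L^\infty}\le C\|\rho\|_{L^\infty}^{4/9}\|\rho\|_{L^{5/3}}^{5/9}.
\end{equation}
These standard inequalities are obtained by splitting each integral between a ball and its complement, and optimizing the radius. The anisotropy of $A[h]$ is described by the matrix $\mathbf a(v)$ defined by
\[
\mathbf a(v)\xi\cdot\xi=\jap v^{-3}\big(|\xi|^2+|v\times\xi|^2\big).
\]

\begin{lemma}\label{lem:coef}
If $0\le h\le N\jap v^{-6}$, then $|b[h]|\le CN\jap v^{-2}$ and $A[h]\le CN\mathbf a(v)$. If moreover $h\geq c_0>0$ on $\BB_\delta(v_1)$, then $A[h]\geq c\,\mathbf a(v)$, where $c>0$ depends only on $c_0$, $\delta$ and $|v_1|$.
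\end{lemma}

\begin{proof}
We have $8\pi A[h]\xi\cdot\xi=\int|(v-w)\times\xi|^2|v-w|^{-3}h(w)\,dw$. The region $|v-w|\geq\jap v/2$ satisfies the upper bounds since $\int\jap w^2h\le CN$. On its complement, $\jap w\geq\jap v/2$, and the contributions to $A[h]$ and $b[h]$ are at most $CN\jap v^{-4}$. For the lower bound, use $|v-w|\le C\jap v$ on $\BB_\delta(v_1)$, and note that the mean of $|(v-w)\times\xi|^2$ over this ball is $|(v-v_1)\times\xi|^2+\frac25\delta^2|\xi|^2$.
\end{proof}

Given $h\geq0$ with $\eps h\le1$, we denote by $\Ll_h$ the operator $\Ll$ in which $E$ is the field generated by $h$, $A=A[F(h)]$ and $B=(1-2\eps h)b[h]$. Since $\nabla_v\cdot b[f]=-f$, the equation in \eqref{eq:main} reads
\begin{equation}\label{eq:Lf}
\Ll_ff=fF(f),\qquad\mbox{where }0\le F(f)\le f.
\end{equation}

\section{On the velocity bounds for the nonlinear equation}\label{sec:bounds}

The core of the paper is the following a priori estimate.

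\begin{proposition}\label{prop:apriori}
Assume \Hai\ and \Hbi. Let $f$ be a weak solution on $[0,T]$ such that $f\le M$. Then
\begin{equation}\label{eq:apriori}
\big\||v|^4f(t)\big\|_{L^\infty}\le Ce^{Ct}\Big(1+\big\||v|^4f_0\big\|_{L^\infty}\Big),\qquad t\in[0,T],
\end{equation}
where $C$ depends only on $M$ and on upper bounds for $\iint\jap v^2f_0$, $|\kappa|C_G$ and $\|\nabla\nu\|_{L^\infty}$.
\end{proposition}

The constant does not depend on $T$, on $\lambda_0$, or on the size of $\Dd$. We first collect the conservation laws and the radial bounds. We then prove the proposition in Subsection \ref{sec:corrector}, and use it to construct weak solutions in Subsection \ref{sec:weak}.

\subsection{Conservation laws and radial bounds}

Let $f$ be a weak solution. Let $\psi(x,v)$ be Lipschitz in $x$ and $C^2$ in $v$, with polynomial growth together with these derivatives. We apply \eqref{eq:green} with $\beta(s)=s$ to $\psi\,\eta(v/m)$, integrate by parts once more in $v$, and let $m\to\infty$. This shows that $t\mapsto\iint f\psi$ is Lipschitz and that
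\begin{equation}\label{eq:moment}
\begin{aligned}
\frac d{dt}\iint f\psi={}&\iint f\big(v\cdot\nabla_x\psi+E\cdot\nabla_v\psi+A[F(f)]:\nabla_v^2\psi\big)\\
&+\iint\big(f\,b[F(f)]+F(f)\,b[f]\big)\cdot\nabla_v\psi\\
&+\int_{\partial\Dd\times\er^3}(v\cdot\nd)^+\,\gamma f\,\big(\psi(x,\Rr_xv)-\psi(x,v)\big).
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:energy}
A weak solution conserves the mass $\iint f$ and the energy $\frac12\iint|v|^2f+\frac12\int\rho\phi$. If $f\le M$, then
\begin{equation}\label{eq:kinetic}
\iint\jap v^2f(t)+\|\rho(t)\|_{L^{5/3}}\le C,
\end{equation}
with $C$ as in Proposition \ref{prop:apriori}. Moreover, $E$ is H\"older continuous on compact subsets of $[0,T]\times\Dd$, with bounds that involve $f$ only through $\sup_t\iint\jap v^2f$ and $\|\jap v^6f\|_{L^\infty}$.
\end{lemma}

\begin{proof}
Set $j=\int vf\,dv$. For $\psi=\psi(x)$, \eqref{eq:moment} gives $\frac d{dt}\int\rho\psi=\int j\cdot\nabla\psi$. Hence the mass is conserved and, by the symmetry of $G$,
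\[
\Big[\int\rho\phi\Big]_s^t=\int\big(\phi(t)+\phi(s)\big)\big(\rho(t)-\rho(s)\big)=-\int_s^t\!\!\int\big(E(t)+E(s)\big)\cdot j(r)\,dx\,dr.
\]
Since $E$ and $j$ belong to $C([0,T];L^2(\Dd))$, we get $\frac d{dt}\frac12\int\rho\phi=-\int E\cdot j$. For $\psi=|v|^2/2$, the collision terms in \eqref{eq:moment} add up, at each position, to
\[
\iint f(v)F(f(w))\Big(\operatorname{tr}a(v-w)-\frac{(v-w)\cdot(v-w)}{4\pi|v-w|^3}\Big)dv\,dw=0.
\]
Thus the energy is conserved. By \eqref{eq:G} and \eqref{eq:interp},
\[
\|\phi\|_{L^\infty}\le C\big(\|\rho\|_{L^1}+\|\rho\|_{L^{5/3}}\big)\le C+C\Big(\iint|v|^2f\Big)^{3/5},
\]
and \eqref{eq:kinetic} follows for either sign of $\kappa$.

Finally, testing with $\psi=\int G(x,\cdot)\chi(x)\,dx$, $\chi\in C_c(\Dd)$, gives $|\partial_t\phi|\le C(\|j\|_{L^1}+\|j\|_{L^\infty})$. Since $-\triangle\phi=\kappa\rho$ is bounded, $\phi(t)$ is bounded in $C^{1,1/2}_{\rm loc}(\Dd)$. The last claim follows by interpolation.
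\end{proof}

\begin{lemma}\label{lem:radial}
Assume \Hai\ and \Hbi, and let $f$ be a weak solution on $[0,T]$. Then $\Ll_f$ satisfies \eqref{eq:K} and \eqref{eq:ell}, and for all $k$,
\begin{equation}\label{eq:radial}
\exp\{-\lambda_0e^{\Lambda t}\jap v^2\}\le f(t,x,v)\le e^{\Lambda_kt}\,\|\jap v^kf_0\|_{L^\infty}\jap v^{-k}.
\end{equation}
The constants $K$, $\Lambda$ and $\Lambda_k$ depend only on $k$ and on upper bounds for $\|f\|_{L^\infty}$, $\|\rho\|_{L^\infty}$, $\|f_0\|_{L^1}$ and $|\kappa|C_G$.
\end{lemma}

\begin{proof}
Condition \eqref{eq:K} follows from \eqref{eq:interp} and \eqref{eq:G}. Let $\underline P$ be the left member of \eqref{eq:radial}, with $\Lambda=C_0K$, and let $g=\underline P-f$. By \eqref{eq:sub} and \eqref{eq:Lf}, $\Ll_fg\le0$. We do not know \eqref{eq:ell} yet, but the proof of Lemma \ref{lem:comp} uses it only in \eqref{eq:drift}. Here
\[
g^+B\cdot\nabla_vg=\tfrac12(1-2\eps\underline P)\,b[f]\cdot\nabla_v(g^+)^2+\tfrac{2\eps}3\,b[f]\cdot\nabla_v(g^+)^3.
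\]
Since $g^+\le1$ and $\nabla_v\cdot b[f]=-f$, an integration by parts bounds the drift term by $C\int(g^+)^2$. Hence $g\le0$.

As $\eps f\le1/2$ for large $|v|$, we have $F(f)\geq\underline P/2$ on a fixed ball of velocities. So \eqref{eq:ell} holds by Lemma \ref{lem:coef}. The upper bound now follows from \eqref{eq:super}, from $\Ll_ff\le\|f\|_{L^\infty}f$ and from Lemma \ref{lem:comp}.
\end{proof}

\subsection{A super-solution adapted to the self-consistent field}\label{sec:corrector}

In this subsection, $f$ is as in Proposition \ref{prop:apriori}, and all the constants have the dependence stated there.

\begin{lemma}[The corrector]\label{lem:corrector}
There exist $R_*\geq2$ and $C$ with the following property. Let $R\geq R_*$, and assume that $|v|^4f\le1000MR^4$ on a time interval $[t_0,t_1]\subset[0,T]$. Set $\ell(v)=(R^2+|v|^2)^{1/2}$. Then there is a Lipschitz function $\Psi$ on $[t_0,t_1]\times\overline\Dd\times\er^3$, smooth in $v$, such that
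\begin{description}
\item[$(c1)$] $|\Psi|\le1$, $|\nabla_v\Psi|\le1$ and $|\nabla_v^2\Psi|\le1/R$;
\item[$(c2)$] $\Psi(t,x,\Rr_xv)\geq\Psi(t,x,v)$ whenever $x\in\partial\Dd$ and $v\cdot\nd(x)>0$;
\item[$(c3)$] $\Tt\Psi\geq2|E|-C\ell$ almost everywhere.
\end{description}
\end{lemma}

\begin{proof}
The assumption and $f\le M$ give $\rho\le CR^3$. By \eqref{eq:interp}, \eqref{eq:field} and \eqref{eq:kinetic},
\begin{equation}\label{eq:crude}
|A[F(f)]|\le CR^2,\qquad|b[f]|+|b[F(f)]|\le CR,\qquad|E|\le CR^{4/3}.
\end{equation}
We introduce a threshold speed, a length and a cut-off on the fast particles:
\[
p=R^{3/4},\qquad r=R^{-2},\qquad\zeta(w)=1-\eta(w/p).
\]
By \eqref{eq:kinetic}, the fast particles carry little mass and momentum:
\begin{equation}\label{eq:fast}
\iint_{\{|w|\geq p\}}f(t,y,w)\,dy\,dw\le Cp^{-2},\qquad\iint_{\{|w|\geq p\}}|w|f(t,y,w)\,dy\,dw\le Cp^{-1}.
\end{equation}

\paragraph{Step 1. A pointwise bound on the field.}
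Set
\[
\omega(z)=\frac1{4r}\Big(1+\frac{|z|}r\Big)^{-5/4},\qquad D(t,x,v)=\iint\omega(x-y)\,|v-w|^2\,\zeta(w)f(t,y,w)\,dy\,dw.
\]
We claim that
\begin{equation}\label{eq:ED}
2|E(t,x)|\le D(t,x,v)+CR\qquad\mbox{for every }v\in\er^3.
\end{equation}
Write $\rho=\rho_1+\rho_2$ with $\rho_2=\int\zeta f\,dw$. Since $\rho_1\le Cp^3$, \eqref{eq:field} gives $|z|^{-2}*\rho_1\le Cp^{4/3}=CR$. The part of $|z|^{-2}*\rho_2$ coming from $|z|\le r$ is at most $CR^3r=CR$. For $|z|>r$ and any $\delta>0$, Young's inequality gives
\[
|z|^{-2}\rho_2\le\delta\,\omega(z)\rho_2^{5/3}+\delta^{-3/2}\omega(z)^{-3/2}|z|^{-5},
\]
and
\[
\int_{\{|z|>r\}}\omega^{-3/2}|z|^{-5}\,dz\le Cr^{-3/8}\int_{\{|z|>r\}}|z|^{-25/8}\,dz=Cr^{-1/2}=CR.
\]
By \eqref{eq:interp} applied to $\zeta f$, we have $\omega*\rho_2^{5/3}\le CD$ for every $v$. Using \eqref{eq:G} and choosing $\delta$ small, we obtain \eqref{eq:ED}.

\paragraph{Step 2. A functional of two particles.}
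Let $h(s)=1-(1+s)^{-1/4}$ and $\xi(z)=h(|z|/r)\,z/|z|$. This vector field is $C^1$, and $|\xi|\le1$. Its gradient is symmetric, with eigenvalues $h'(|z|/r)/r=\omega(z)$ and $h(|z|/r)/|z|$. The latter is at least $\omega(z)$ because $h$ is concave and $h(0)=0$. Define
\[
\Theta(x,v,y,w)=\xi(x-y)\cdot(v-w)-\nu(x)\cdot v-\nu(y)\cdot w.
\]
Then $\Theta$ is linear in $(v,w)$, $|\Theta|\le2(|v|+|w|)$, and
\begin{equation}\label{eq:free}
(v\cdot\nabla_x+w\cdot\nabla_y)\Theta\geq\omega(x-y)|v-w|^2-C(|v|^2+|w|^2).
\end{equation}
The terms containing $\nu$ ensure that $\Theta$ does not decrease when either particle is reflected. If $x\in\partial\Dd$ and $v\cdot\nd(x)>0$, then
\begin{equation}\label{eq:bounce1}
\Theta(x,\Rr_xv,y,w)-\Theta(x,v,y,w)=2(v\cdot\nd(x))\big(1-\xi(x-y)\cdot\nd(x)\big)\geq0.
\end{equation}
If $y\in\partial\Dd$ and $w\cdot\nd(y)>0$, then
\begin{equation}\label{eq:bounce2}
\Theta(x,v,y,\Rr_yw)-\Theta(x,v,y,w)=2(w\cdot\nd(y))\big(1+\xi(x-y)\cdot\nd(y)\big)\geq0.
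\end{equation}

\paragraph{Step 3. Averaging over the fast particles.}
We set
\[
\Psi_0(t,x,v)=\iint\Theta(x,v,y,w)\,\zeta(w)f(t,y,w)\,dy\,dw,\qquad\Psi=\eta(v/R^{4/3})\,\Psi_0.
\]
The function $\Psi_0$ is affine in $v$. Its coefficients are $C^1$ in $x$ and, by \eqref{eq:moment}, Lipschitz in $t$. By \eqref{eq:fast}, for $|v|\le2R^{4/3}$,
\[
|\Psi_0|\le C(|v|p^{-2}+p^{-1})\le CR^{-1/6},\qquad|\nabla_v\Psi_0|\le CR^{-3/2}.
\]
This gives $(c1)$ if $R_*$ is large. Property $(c2)$ follows from \eqref{eq:bounce1}, since $\eta$ is radial.

To prove $(c3)$, fix $(x,v)$ with $|v|\le2R^{4/3}$ and apply \eqref{eq:moment} to $\psi(y,w)=\Theta(x,v,y,w)\zeta(w)$. The boundary term is nonnegative by \eqref{eq:bounce2}. The function $\psi$ vanishes for $|w|\le p$, and $|\nabla_w\psi|\le C\ell(v)/p$, $|\nabla^2_w\psi|\le C\ell(v)/p^2$. By \eqref{eq:crude} and \eqref{eq:fast}, the terms due to the field and to the collisions are bounded by
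\[
Cp^{-2}\ell\,\Big(\frac{R^{4/3}}p+\frac{R^2}{p^2}\Big)=C\ell\,\big(R^{-11/12}+R^{-1}\big)\le C\ell.
\]
Adding $v\cdot\nabla_x\Psi_0$ and using \eqref{eq:free}, \eqref{eq:fast} and \eqref{eq:kinetic}, we get
\[
\Tt\Psi_0\geq D-C(|v|^2p^{-2}+1)-C\ell.
\]
Since $|v|^2p^{-2}\le2|v|R^{-1/6}$, \eqref{eq:ED} yields $\Tt\Psi_0\geq2|E|-C\ell$ on the support of $\eta(v/R^{4/3})$. Where this cut-off differs from $1$, we have $|E|\le CR^{4/3}\le C\ell$. As $\Tt\Psi=\eta(v/R^{4/3})\Tt\Psi_0$, $(c3)$ follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:apriori}]
Let $N(t)=\||v|^4f(t)\|_{L^\infty}$, which is bounded on $[0,T]$ by the definition of weak solutions. Given $[t_0,t_1]\subset[0,T]$, define $\overline N$ and $R$ by
\[
\overline N=\sup_{[t_0,t_1]}N=1000MR^4.
\]
Assume that $R\geq R_*$, and introduce the corrected speed $s=\ell-\Psi$. By $(c1)$,
\[
\ell/2\le s\le3\ell/2,\qquad|\nabla_vs|\le2,\qquad|\nabla_v^2s|\le C/R.
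\]
By $(c3)$, $\Tt s+E\cdot\nabla_vs\le C\ell$. With \eqref{eq:crude}, this gives $\Ll_fs\le C\ell$, and then
\[
\Ll_f(s^{-4})=-4s^{-5}\Ll_fs-20s^{-6}A[F(f)]\nabla_vs\cdot\nabla_vs\geq-C_1s^{-4}.
\]
Set $\Lambda=C_1+M$, which does not depend on $R$, and
\[
\overline P=\tfrac{81}8\big(MR^4+N(t_0)\big)\,e^{\Lambda(t-t_0)}s^{-4}.
\]
Then $\Ll_f\overline P\geq M\overline P$, whereas $\Ll_ff\le Mf$. Since $s^4\le\frac{81}8(R^4+|v|^4)$, we have $f(t_0)\le\overline P(t_0)$. By $(c2)$, $\overline P(t,x,v)\geq\overline P(t,x,\Rr_xv)$ for $x\in\partial\Dd$ and $v\cdot\nd(x)<0$. Lemma \ref{lem:comp} applies to $f-\overline P$ thanks to Lemma \ref{lem:radial}, and gives $f\le\overline P$. As $|v|\le2s$,
\[
\overline N\le162\,e^{\Lambda(t_1-t_0)}\Big(\frac{\overline N}{1000}+N(t_0)\Big).
\]
If $t_1-t_0\le1/\Lambda$, the prefactor is less than $500$, so that $\overline N\le1000N(t_0)$. Including the case $R<R_*$, we have shown that
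\[
\sup_{[t_0,t_1]}N\le1000\max\{N(t_0),MR_*^4\}\qquad\mbox{whenever }t_1-t_0\le1/\Lambda.
\]
Iterating this inequality proves \eqref{eq:apriori}.
\end{proof}

\subsection{Construction of a weak solution}\label{sec:weak}

\begin{proposition}\label{prop:weak}
Under \Hai\ and \Hbi, there exist $T^*\in(0,\infty]$ and a function $f$ which is a weak solution on $[0,T]$ for all $T<T^*$, and which satisfies $(a)$ and $(b)$ in Theorem \ref{thm:wp}.
\end{proposition}

\begin{proof}
\emph{Step 1. Local existence.} Let $N_0=\|\jap v^6f_0\|_{L^\infty}$. If $0\le h\le2N_0\jap v^{-6}$ and $\eps h\le1$, then $\Ll_h$ satisfies \eqref{eq:K} with a constant $K=K(N_0)$, nondecreasing in $N_0$. Set
\[
\Lambda=(C_0+C_6)K+4N_0,\qquad\tau=\Lambda^{-1}\log2,\qquad\underline P=\exp\{-\lambda_0e^{\Lambda t}\jap v^2\},
\]
and
\[
\mathcal K=\big\{h\in L^2(Q_\tau)\ ;\ \underline P\le h\le2N_0\jap v^{-6},\ \eps h\le1\big\}.
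\]
This set is closed and convex, and it contains $f_0$. By Lemma \ref{lem:coef}, \eqref{eq:ell} holds uniformly for $h\in\mathcal K$. Let $f=\mathcal S(h)$ be the solution to
\[
\Ll_hf=h^2(1-\eps f),\qquad f(0)=f_0,
\]
given by Lemma \ref{lem:linear}. We use Lemma \ref{lem:comp} three times. It first gives $\eps f\le1$. Then $\Ll_hf\geq0$, so $f\geq\underline P$ by \eqref{eq:sub}. Finally $\Ll_hf\le h^2\le4N_0^2\jap v^{-6}$, so $f\le N_0e^{\Lambda t}\jap v^{-6}$ by \eqref{eq:super}. Thus $\mathcal S$ maps $\mathcal K$ into itself.

By Theorem \ref{thm:holder}, $\mathcal S(\mathcal K)$ is equicontinuous on compact subsets of $Q_\tau$. Being dominated by $2N_0\jap v^{-6}$, it is relatively compact in $L^2(Q_\tau)$. If $h_m\to h$ in $\mathcal K$, the coefficients of $\Ll_{h_m}$ stay bounded and converge in $L^2_{\rm b}$, while $\nabla_v\mathcal S(h_m)$ stays bounded in $L^2_{\rm b}$. By Remark \ref{rem:spec} and uniqueness for the linear problem, $\mathcal S(h_m)\to\mathcal S(h)$. Schauder's theorem provides a fixed point $f$, which solves \eqref{eq:Lf}. It is rapidly decreasing by \eqref{eq:super} and Lemma \ref{lem:comp}, hence it is a weak solution on $[0,\tau]$.

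\emph{Step 2. Continuation.} The function $f(\tau)$ again satisfies \Hai\ and \Hbi, and $\tau$ does not depend on $\lambda_0$. We repeat Step 1 indefinitely and call $T^*$ the total time. Suppose that $T^*<\infty$. Then $\|\jap v^6f(t)\|_{L^\infty}$ is unbounded on $[0,T^*)$. If $f$ were bounded on $[0,T^*)$, Proposition \ref{prop:apriori} would bound $\rho$, and \eqref{eq:radial} would bound $\jap v^6f$. Therefore $f$ is unbounded, which proves $(a)$.

For $(b)$, set $m(t)=\|f(t)\|_{L^\infty}$, fix $t_0<T^*$, and let $P(t)=m(t_0)\exp\int_{t_0}^tm$. Since $\Ll_f(f-P)\le m(f-P)$, Lemma \ref{lem:comp} gives $m\le P$, hence $P'\le P^2$. As $P$ is unbounded on $[t_0,T^*)$, this forces $(T^*-t_0)\,m(t_0)\geq1$.
\end{proof}

\section{Well-posedness for the system with specular boundary condition}\label{sec:wp}

\subsection{Regularity up to the wall}

We straighten the wall in normal coordinates, as in \cite{BJ}, and extend the solution by mirror symmetry, as in \cite{GHJO,DGY,Zhu}. Large velocities are handled by the anisotropic scaling of Cameron, Silvestre and Snelson \cite{CSS}.

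\begin{proposition}\label{prop:reg}
Let $f\in\Yy_T$ have a specular trace, with $f\geq0$, $\eps f\le1$ and
\begin{equation}\label{eq:general}
\Tt f=\nabla_v\cdot(A[F(f)]\nabla_vf)+B'\cdot\nabla_vf+S,\qquad|B'|\le K,\qquad f+|S|\le N_k\jap v^{-k}\ \mbox{ for all }k.
\end{equation}
Assume that $F(f)\geq c_0>0$ on $\mathcal U\times\BB$, where $\mathcal U$ is relatively open in $(0,T)\times\overline\Dd$ and $\BB$ is a ball. Then:
\begin{description}
\item[$(i)$] $f$ is locally H\"older continuous on $\mathcal U\times\er^3$;
\item[$(ii)$] $\nabla_vf$ is rapidly decreasing, uniformly on compact subsets of $\mathcal U$;
\item[$(iii)$] away from $\partial\Dd$, $\nabla_vf$, $A[F(f)]$, $b[F(f)]$ and $b[f]$ are locally H\"older continuous on $\mathcal U\times\er^3$.
\end{description}
The corresponding bounds involve $f$ only through $K$, $(N_k)$, $c_0$ and $\BB$.
\end{proposition}

\begin{proof}
We work near a point of $\mathcal U$.

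\emph{Step 1. Mirror extension.} Suppose first that the point lies on the wall. Let $y'\mapsto\pi(y')$ be a local $C^3$ parametrization of $\partial\Dd$. The map $X(y)=\pi(y')-y_3\nd(\pi(y'))$ is a local $C^2$ diffeomorphism, in which $\Dd$ corresponds to $y_3>0$. Set $J=DX$ and $\mathsf R=\operatorname{diag}(1,1,-1)$. The first two columns of $J$ are orthogonal to $\nd$ and the third is $-\nd$, so
\begin{equation}\label{eq:JR}
J(y)\mathsf R=\Rr_{\pi(y')}J(y).
\end{equation}
Define $u(t,y,w)=f(t,X(y),J(y)w)$ for $y_3>0$, and $u(t,y,w)=u(t,\mathsf Ry,\mathsf Rw)$ for $y_3<0$. For $y_3>0$, the chain rule, applied to the regularizations of Appendix \ref{app:trace}, gives
\[
\partial_tu+w\cdot\nabla_yu=\Tt f+J^{-1}D^2X[w,w]\cdot\nabla_wu.
\]
By \eqref{eq:JR} and the specular condition, the two traces of $u$ on $\{y_3=0\}$ coincide. Consequently, on $\mathcal V\times\er^3$, where $\mathcal V$ is a full ball in the variables $(t,y)$,
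\begin{equation}\label{eq:u}
\partial_tu+w\cdot\nabla_yu=\nabla_w\cdot(\widetilde A\nabla_wu)+\widetilde B\cdot\nabla_wu+\widetilde S,
\end{equation}
where $|\widetilde B|\le C\jap w^2$ and $\widetilde S$ is rapidly decreasing. Let $\widehat J(y)=J(y',|y_3|)$, which is Lipschitz. Then
\begin{equation}\label{eq:Atilde}
\widetilde A(t,y,\cdot)=\mathsf k(y,\cdot)*F(u(t,y,\cdot)),\qquad\mathsf k(y,w)=|\det\widehat J|\,\widehat J^{-1}a(\widehat Jw)\widehat J^{-\top}.
\end{equation}
For $y_3>0$, this is a change of variables. It remains true for $y_3<0$, because \eqref{eq:JR} implies $\mathsf R\,\mathsf k(y,\mathsf Rw)\,\mathsf R=\mathsf k(y,w)$. Near an interior point, \eqref{eq:u} and \eqref{eq:Atilde} hold with $u=f$ and $\widehat J=I$.

\emph{Step 2. H\"older continuity.} Let $z_0=(t_0,y_0,w_0)$, with $(t_0,y_0)$ in a smaller ball. Set
\[
\Gamma=\widehat J(y_0)^{-1}\mathbf a\big(\widehat J(y_0)w_0\big)^{1/2},\qquad\Phi(t,y,w)=(t_0+r^2t,\ y_0+r^2tw_0+r^3\Gamma y,\ w_0+r\Gamma w),
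\]
where $r\le c\jap{w_0}^{-4}$ and $c$ is small. We have $|\Gamma|\le C$ and $|\Gamma^{-1}|\le C\jap{w_0}^{3/2}$. On the cylinder $\Cc_1$ of Appendix \ref{app:recalls}, the function $u\circ\Phi$ solves an equation of the form \eqref{eq:model}, with coefficients
\[
\Gamma^{-1}(\widetilde A\circ\Phi)\Gamma^{-\top},\qquad r\,\Gamma^{-1}\widetilde B\circ\Phi,\qquad r^2\widetilde S\circ\Phi.
\]
The drift is bounded uniformly in $z_0$. By Lemma \ref{lem:coef}, $\widetilde A\xi\cdot\xi$ is comparable to
\[
\jap w^{-3}\big(|\xi|^2+|\widehat Jw\times\widehat J^{-\top}\xi|^2\big).
\]
On $\Phi(\Cc_1)$ we have $|y-y_0|\le\jap{w_0}^{-1}$ and $|w-w_0|\le1$, so the cross product differs from its value at $z_0$ by at most $C|\xi|$. Hence $\widetilde A$ is comparable to $\Gamma\Gamma^\top$ there, and the rescaled equation is elliptic uniformly in $z_0$.

We apply Theorem \ref{thm:holder} with $r=c\jap{w_0}^{-4}$. The Lipschitz constant of $\Phi^{-1}$ is at most $C\jap{w_0}^{15}$, while $u$ and $\widetilde S$ are rapidly decreasing. Therefore, for some $\alpha\in(0,1)$ and all $k$,
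\begin{equation}\label{eq:holder}
|u(z)-u(z_0)|\le C_k\jap{w_0}^{-k}|z-z_0|^\alpha
\end{equation}
when $z=(t,y,w)$ satisfies $t\le t_0$ and $|z-z_0|\le c'\jap{w_0}^{-15}$. For $c'\jap{w_0}^{-15}\le|z-z_0|\le1$, \eqref{eq:holder} follows from the decay of $u$. The restriction $t\le t_0$ is removed by exchanging the two points. This proves $(i)$.

\emph{Step 3. The velocity gradient.} Since $|\mathsf k|+|\nabla_y\mathsf k|\le C/|w|$, \eqref{eq:Atilde} and \eqref{eq:holder} show that $\widetilde A$ is $\alpha$-H\"older continuous, uniformly in $w$ and across $\{y_3=0\}$. In the interior, the same argument applies to $b[f]$ and $b[F(f)]$. We shrink the ball once more and take $r=c\jap{w_0}^{-4/\alpha}$. The H\"older seminorm of the rescaled matrix is then at most $C\jap{w_0}^3r^\alpha\le C$. Lemma \ref{lem:grad} shows that $\nabla_wu$ is locally H\"older continuous and that $|\nabla_wu(z_0)|\le C_k\,r^{-1}|\Gamma^{-1}|\jap{w_0}^{-k}$ for all $k$. This proves $(ii)$ and $(iii)$.
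\end{proof}

\begin{lemma}\label{lem:classical}
Let $f$ solve \eqref{eq:Lf} in the sense of distributions on $(0,T)\times\Dd\times\er^3$. Assume that $f$, $\nabla_vf$, $E$, $A[F(f)]$, $b[F(f)]$ and $b[f]$ are locally H\"older continuous, and that $A[F(f)]$ is positive definite. Then $\Tt f$ and $\nabla_v^2f$ are continuous, and the equation holds pointwise.
\end{lemma}

\begin{proof}
Let $\chi$ and $\chi_1$ be smooth cut-off functions with compact support in the domain, with $\chi_1=1$ near the support of $\chi$. Set $\overline A=\chi_1A[F(f)]+(1-\chi_1)I$. Then $U=\chi f$ solves
\[
\Tt U=\nabla_v\cdot(\overline A\nabla_vU)-(\nabla_v\cdot\overline A)\cdot\nabla_vU+\overline S\quad\mbox{on }(0,T)\times\er^6,\qquad U(0)=0,
\]
where $\overline S$ is H\"older continuous with compact support. Theorem \ref{thm:schauder} provides a bounded classical solution to the same problem. The difference $g$ of the two solutions is bounded, and the energy estimate with the weight $\theta=(1+|x|^2+|v|^2)^{-4}$ gives $\iint\theta g^2(t)\le C\int_0^t\iint\theta g^2$. Thus $g=0$.
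\end{proof}

By Lemma \ref{lem:radial}, Proposition \ref{prop:reg} applies to the weak solution of Proposition \ref{prop:weak}, with $\mathcal U=(0,T)\times\overline\Dd$. Lemmas \ref{lem:energy} and \ref{lem:classical} then show that this solution is classical. This proves Theorem \ref{thm:wp}, except for $(c)$.

\subsection{Construction of a solution for general data}\label{sec:construction}

We now prove Theorem \ref{thm:global}. If $\Dd$ is bounded, set $\Dd_m=\Dd$. If $\Dd=\er^3$, set $\Dd_m=\BB_m$, with the Newton kernel and $\nu(x)=x/m$. For large $m$, let $f_m$ be the global solution on $\Dd_m$ constructed above from the datum
\[
f_{0,m}=\max\{f_0,\ e^{-m\jap v^2}\}.
\]
Proposition \ref{prop:apriori} applies with $M=1/\eps$ and with a constant independent of $m$. Together with \eqref{eq:field} and \eqref{eq:kinetic}, it gives $\|\rho_m(t)\|_{L^\infty}+\|E_m(t)\|_{L^\infty}\le Ce^{Ct}$. By Lemma \ref{lem:radial}, on each interval $[0,T]$ and uniformly in $m$, the $f_m$ are rapidly decreasing and the operators $\Ll_m:=\Ll_{f_m}$ satisfy \eqref{eq:K}. In particular, there exists $R_1$ such that $\eps f_m\le1/2$ for $|v|\geq R_1$ and $t\le T$.

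Let $\Oo$ be the set of points of $(0,\infty)\times\overline\Dd$ for which there exist a relative neighborhood $\mathcal U$, a ball $\BB$ and $c_0>0$ such that $F(f_m)\geq c_0$ on $\mathcal U\times\BB$ for all large $m$. The next lemma adapts the mass spreading method of \cite{HST19,GH26} to a domain with a wall.

\begin{lemma}\label{lem:spread}
$\Oo=(0,\infty)\times\overline\Dd$.
\end{lemma}

\begin{proof}
\emph{Step 1. Short times.} Let $\varphi\in C^2_c(\Dd\times\er^3)$ be nonnegative. The functions $\Ll_m\varphi$ and $\Ll_mf_m$ are uniformly bounded for $t\le1$. By Lemma \ref{lem:comp}, for $t\le1$ and $m$ large,
\begin{equation}\label{eq:initial}
\begin{aligned}
\varphi\le f_0\quad&\Longrightarrow\quad f_m\geq\varphi-C_\varphi t,\\
\varphi\le\eps^{-1}-f_0\quad&\Longrightarrow\quad f_m\le\eps^{-1}+e^{-m}-\varphi+C_\varphi t.
\end{aligned}
\end{equation}
Both premises hold if $\varphi\le F(f_0)$. By \Haii, $\Oo$ contains the product of an interval $(0,t_1)$ and a ball of $\Dd$.

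\emph{Step 2. Spreading in velocity.} Let $(t_0,x_0)\in\Oo$ with $x_0\in\Dd$, and let $\mathcal U$, $\BB=\BB_\delta(v_1)$ and $c_0$ be as in the definition of $\Oo$. For $r$ small and $L$ arbitrary, set
\[
q=\frac{|t-t_0|^2+|x-x_0|^2}{r^2}+\frac{|v-v_1|^2}{L^2},\qquad P=c_0\big(e^{-\mu q}-e^{-\mu}\big).
\]
On the open set $\{q<1,\ |v-v_1|>\delta\}$, Lemma \ref{lem:coef} gives $\Ll_mP\le c_0e^{-\mu q}(C\mu-c\mu^2)$. This is negative for a large $\mu$ independent of $m$. We have $f_m\geq P$ on the boundary of this set and $\Ll_m(f_m-P)>0$ inside, so $f_m-P$ cannot have a negative minimum. Hence $f_m\geq c>0$ on $\{q\le1/2\}$. It follows that, for $m$ large, the $f_m$ are uniformly positive on every compact subset of $\Oo\times\er^3$ which does not meet the wall.

\emph{Step 3. Spreading in position.} Assume that $\overline{\BB_{2r}(x_0)}\subset\Dd$ and that $\{t_0\}\times\overline{\BB_{2r}(x_0)}\subset\Oo$, with $r\le1$ and $t_0\le T-2$. Let $x_1\in\overline\Dd$ and $0<\tau\le r$. For $t_0\le t\le t_0+2\tau$, set
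\[
\varphi(t,x,v)=\eta\Big(\frac{x-(t-t_0)v-x_0}r\Big)\,\eta\Big(\frac{\tau v-(x_1-x_0)}r\Big).
\]
On the support of $\varphi$, $|x-x_0|\le2|x_1-x_0|+6r$. The function $\varphi$ vanishes on $\Sigma_T^-$ in the two following cases:
\begin{description}
\item[$(\alpha)$] $|x_1-x_0|\le4r$ and $\overline{\BB_{14r}(x_0)}\subset\Dd$;
\item[$(\beta)$] $x_1\in\partial\Dd$, $x_0=x_1-10r\,\nd(x_1)$ and $r$ is small.
\end{description}
Indeed, in case $(\beta)$ we have $|x-x_1|\le36r$ and $|\tau v-10r\,\nd(x_1)|\le2r$ on the support, so that $v\cdot\nd(x)>0$ at its points on the wall.

We have $\Tt\varphi=0$ and $|\nabla_v\varphi|+|\nabla_v^2\varphi|\le C\tau/r$, hence $\Ll_m\varphi\le CK\tau/r$. By Step 2, $f_m(t_0)\geq c\varphi(t_0)$ for some $c>0$ and all large $m$. In both cases, Lemma \ref{lem:comp} gives
\[
f_m\geq c\big(\varphi-CK\tau(t-t_0)/r\big).
\]
Suppose that $2CK\tau^2/r\le1/2$ and $r/(2\tau)\geq R_1+2$, which holds for $\tau\le\tau_0(r,T)$. For $(t,x)$ near $(t_0+\tau,x_1)$, we then have $f_m\geq c/2$ on the ball of velocities with center $(x_1-x_0)/\tau$ and radius $r/(2\tau)$. This ball contains a unit ball included in $\{|v|\geq R_1\}$, on which $F(f_m)\geq c/4$. Thus $(t_0+\tau,x_1)\in\Oo$ for all $\tau\le\tau_0(r,T)$.

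\emph{Step 4. Conclusion.} Starting from Step 1 and iterating case $(\alpha)$ in time, we get $(0,\infty)\times\overline{\BB_{2r}(x_0)}\subset\Oo$ for some $x_0$ and all small $r$. Whenever this inclusion holds at a point $x_0$ such that $\overline{\BB_{14r}(x_0)}\subset\Dd$, case $(\alpha)$ extends it to $\overline{\BB_{4r}(x_0)}$, since $\tau$ can be arbitrarily small. As $\Dd$ is connected, a chain of balls gives $(0,\infty)\times\Dd\subset\Oo$. Case $(\beta)$ gives the points of the wall.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:global}]
By Lemma \ref{lem:spread}, the bounds of Proposition \ref{prop:reg} hold locally on $(0,\infty)\times\overline\Dd$, uniformly for large $m$. Along a subsequence, $f_m\to f$ locally uniformly on $(0,\infty)\times\overline\Dd\times\er^3$, and $\nabla_vf_m\to\nabla_vf$ locally uniformly away from the wall. By the uniform decay, the collision coefficients and the densities converge locally uniformly. The densities are bounded in $L^1\cap L^\infty$, so by \eqref{eq:G} the fields converge to the field of $f$.

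Hence $f$ solves \eqref{eq:Lf} in the sense of distributions and satisfies \eqref{eq:spec} pointwise. It inherits the bounds on $f_m$, $\rho_m$ and $E_m$, the ellipticity, and the H\"older estimates of Proposition \ref{prop:reg} and Lemma \ref{lem:energy}. Lemma \ref{lem:classical}, whose proof is local, shows that the equation holds pointwise. By \eqref{eq:moment}, the functions $t\mapsto\iint f_m\psi$ are uniformly Lipschitz on $[0,1]$ for $\psi\in C_c^\infty(\Dd\times\er^3)$, so $f(t)\to f_0$ in the sense of distributions. If $f_0$ is continuous, \eqref{eq:initial} shows that the convergence is locally uniform.
\end{proof}

\subsection{Uniqueness}

We prove Theorem \ref{thm:wp}-$(c)$. Let $f$ be the solution of Proposition \ref{prop:weak}, and extend it by $f(t)=f_0$ for $-1<t<0$. For negative times, \eqref{eq:general} holds with $B'=0$ and
\[
S=v\cdot\nabla_xf_0-A[F(f_0)]:\nabla_v^2f_0-b[F(f_0)]\cdot\nabla_vf_0.
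\]
By \Hbii, this source is rapidly decreasing and the trace is specular. As $f$ is continuous in time with values in $L^2$, \eqref{eq:general} holds across $t=0$. Proposition \ref{prop:reg}-$(ii)$ shows that $\nabla_vf$ is rapidly decreasing on the whole of $Q_T$, for any $T<T^*$.

Let $\widetilde f$ be another weak solution on $[0,T]$ with the same datum, and let $\widetilde E$ be its field. By Lemma \ref{lem:radial}, $A[F(\widetilde f)]\geq c\jap v^{-3}I$. The difference $g=\widetilde f-f$ has a specular trace and satisfies
\begin{gather*}
\Tt g+\widetilde E\cdot\nabla_vg=\nabla_v\cdot\big(A[F(\widetilde f)]\nabla_vg+H\big),\\
H=A[F(\widetilde f)-F(f)]\nabla_vf-b[g]F(f)-b[\widetilde f]\big(F(\widetilde f)-F(f)\big)-(\widetilde E-E)f.
\end{gather*}
Set $Y(t)=\iint\jap v^4g^2(t)$. We apply \eqref{eq:green} with $\beta(s)=s^2$ and $\psi=\jap v^4\eta^2(v/m)$. The boundary term vanishes. Young's inequality and the limit $m\to\infty$ give
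\[
Y(t)\le C\int_0^t\Big(Y(s)+\iint\jap v^7|H(s)|^2\Big)ds.
\]
We have $|F(\widetilde f)-F(f)|\le|g|$ and $\|g\|_{L^1_v}\le C\|\jap v^2g\|_{L^2_v}$. The four terms of $H$ are controlled by
\begin{gather*}
\big|A[F(\widetilde f)-F(f)]\big|\le C\|\jap v^2g\|_{L^2_v},\qquad\|b[g]\|_{L^6_v}\le C\|g\|_{L^2_v},\\
|b[\widetilde f]|\le C\jap v^{-2},\qquad\|\widetilde E-E\|^2_{L^2(\Dd)}\le CY.
\end{gather*}
These follow respectively from the Cauchy-Schwarz inequality, the Hardy-Littlewood-Sobolev inequality, Lemma \ref{lem:coef}, and Young's convolution inequality with \eqref{eq:G}. Since $f$ and $\nabla_vf$ are rapidly decreasing, we obtain $\iint\jap v^7|H|^2\le CY$. Gronwall's Lemma gives $Y=0$, which completes the proof of Theorem \ref{thm:wp}.

\appendix
\section{Appendix}

\subsection{Quoted results}\label{app:recalls}

Let $\Cc_r=(-r^2,0]\times\BB_{r^3}\times\BB_r$, and consider the equation
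\begin{equation}\label{eq:model}
\Tt U=\nabla_v\cdot(A\nabla_vU)+B\cdot\nabla_vU+S,\qquad\Lambda^{-1}I\le A\le\Lambda I,\quad|B|\le\Lambda,
\end{equation}
with measurable coefficients and bounded $S$. A solution is a bounded function $U$, with $\nabla_vU\in L^2$, which satisfies \eqref{eq:model} in the sense of distributions. This class of equations is invariant under the Galilean maps $(t,x,v)\mapsto(t_0+t,x_0+x+tv_0,v_0+v)$, and under the dilations $\mathsf d_r(t,x,v)=(r^2t,r^3x,rv)$ for $r\le1$.

\begin{theorem}[Golse, Imbert, Mouhot and Vasseur \cite{GIMV}]\label{thm:holder}
There exist $\alpha\in(0,1)$ and $C$, depending only on $\Lambda$, such that every solution to \eqref{eq:model} in $\Cc_1$ satisfies
\[
\|U\|_{C^\alpha(\Cc_{1/2})}\le C\big(\|U\|_{L^2(\Cc_1)}+\|S\|_{L^\infty(\Cc_1)}\big).
\]
\end{theorem}

\begin{theorem}[Bouchut \cite{Bo02}; see also \cite{GIMV}, Section 2]\label{thm:compact}
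Assume that $\Tt W_m=\nabla_v\cdot H_m+S_m$ on an open set, where $W_m$, $\nabla_vW_m$, $H_m$ and $S_m$ are bounded in $L^2_{\rm loc}$. Then $(W_m)$ is relatively compact in $L^2_{\rm loc}$.
\end{theorem}

\begin{theorem}[a special case of Anceschi and Zhu \cite{AZ}, Proposition 3.3]\label{thm:schauder}
On $(0,T]\times\er^6$, let $A$ be a symmetric, uniformly elliptic and H\"older continuous matrix, equal to $I$ outside a compact set. Let $S$ be H\"older continuous with compact support. Then the problem $\Tt U=A:\nabla_v^2U+S$, $U(0)=0$, has a bounded continuous solution for which $\Tt U$, $\nabla_vU$ and $\nabla_v^2U$ are continuous for $t>0$.
\end{theorem}

\subsection{Proof of Lemma \ref{lem:trace}}\label{app:trace}

Using a partition of unity in $x$, write $g$ as a finite sum of elements of $\Yy_T$ with small supports in $x$. Translate each of them by $\delta$ in a fixed direction transversal to the wall, and mollify it in $x$ at a scale $c\delta$, in such a way that only values in $\Dd$ are used. These operations commute with $\Tt$ and $\nabla_v$. The sum $g_\delta$ is smooth in $x$ on $\overline\Dd$, is bounded in $L^\infty_{\rm b}$, and solves $\Tt g_\delta=\nabla_v\cdot H_\delta+S_\delta$. Moreover $(g_\delta,\nabla_vg_\delta,H_\delta,S_\delta)\to(g,\nabla_vg,H,S)$ in $L^2_{\rm b}$.

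Locally in $v$, $g_\delta\in L^2_{t,x}H^1_v$ and $\partial_tg_\delta\in L^2_{t,x}H^{-1}_v$. The usual chain rule for such functions shows that \eqref{eq:green} holds for $g_\delta$, and also for $g_\delta-g_{\delta'}$. In the latter, take $\beta(s)=s^2$ and $\psi=t(T-t)(v\cdot\nu(x))\eta(v/L)$. We find
\[
\int_{\Sigma_T}t(T-t)\,(v\cdot\nd)^2\,\eta(v/L)\,|g_\delta-g_{\delta'}|^2\longrightarrow0\qquad\mbox{as }\delta,\delta'\to0.
\]
Since $(g_\delta)$ is bounded in $L^\infty_{\rm b}(\Sigma_T)$, it converges in $L^2_{\rm b}(\Sigma_T)$. We call $\gamma g$ its limit, which has the stated bounds by construction. The choice $\psi=\eta(v/L)$, after an average over one of the two end times, now shows that $(g_\delta)$ is a Cauchy family in $C([0,T];L^2_{\rm b})$. Finally, $\beta'(g_\delta)\to\beta'(g)$ weakly in $L^2_{t,x}H^1_v$, locally in $v$, and we can pass to the limit in \eqref{eq:green}.

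\subsection{A local estimate on the velocity gradient}

We include a proof of the following estimate of Schauder type, because the drift in \eqref{eq:u} is discontinuous. It follows the perturbation method of Caffarelli \cite{Caf}.

\begin{lemma}\label{lem:grad}
Let $U$ solve \eqref{eq:model} in $\Cc_1$, with $[A]_{C^\alpha(\Cc_1)}\le\Lambda$ for some $\alpha\in(0,1)$. Then
\[
\|\nabla_vU\|_{C^{\alpha/3}(\Cc_{1/2})}\le C(\Lambda,\alpha)\big(\|U\|_{L^\infty(\Cc_1)}+\|S\|_{L^\infty(\Cc_1)}\big).
\]
\end{lemma}

\begin{proof}
We may assume that $\|U\|_{L^\infty}+\|S\|_{L^\infty}\le1$. Let $\|\cdot\|_r$ denote the quadratic mean on $\Cc_r$.

\emph{Step 1.} We claim that there exist $\theta\in(0,1/2)$, $\delta\in(0,1)$ and $C_1$ with the following property. Let $W$ solve
\[
\Tt W=\nabla_v\cdot(A\nabla_vW+H)+B\cdot\nabla_vW+S\quad\mbox{in }\Cc_1,
\]
with $\Lambda^{-1}I\le A\le\Lambda I$, $\|W\|_1\le1$ and $|A-A(0)|+|B|+|H|+|S|\le\delta$. Then $\|W-p-q\cdot v\|_\theta\le\theta^{1+\alpha}$ for some $p\in\er$ and $q\in\er^3$ with $|q|\le C_1$.

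If $\delta=0$, the coefficients are constant. The representation of $W$ by Kolmogorov's fundamental solution gives $\|W\|_{C^2(\Cc_{1/2})}\le C_1$, hence $|W-W(0)-\nabla_vW(0)\cdot v|\le C_2\theta^2$ on $\Cc_\theta$. Fix $\theta$ such that $C_2\theta^2\le\theta^{1+\alpha}/2$.

If no $\delta>0$ were suitable, there would be counterexamples $W_m$ with $\delta_m\to0$. The local energy inequality bounds $W_m$ in $L^\infty_tL^2_{x,v}$, and $\nabla_vW_m$ in $L^2$, on each $\Cc_r$ with $r<1$. By Theorem \ref{thm:compact} and the first of these bounds, a subsequence converges in $L^2(\Cc_r)$, for all $r<1$, to a solution with $\delta=0$. This contradicts the choice of $\theta$.

\emph{Step 2.} Let $z_0\in\Cc_{1/2}$. Composing $U$ with the Galilean map at $z_0$ and with $\mathsf d_{r_0}$, we get a solution $U_0$ in $\Cc_1$ whose coefficients satisfy
\[
|A_0-A_0(0)|\le C(r_0r)^\alpha\ \mbox{ on }\Cc_r\ \ (r\le1),\qquad|B_0|+|S_0|\le Cr_0.
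\]
We construct $l_j=p_j+q_j\cdot v$, with $l_0=0$, such that
\[
\|U_0-l_j\|_{\theta^j}\le\theta^{j(1+\alpha)},\qquad|q_{j+1}-q_j|\le C_1\theta^{j\alpha}.
\]
Given $l_j$, the function $W_j=\theta^{-j(1+\alpha)}(U_0-l_j)\circ\mathsf d_{\theta^j}$ solves the equation of Step 1, since $\Tt l_j=0$. Up to composition with $\mathsf d_{\theta^j}$, its coefficients are
\[
A=A_0,\quad B=\theta^jB_0,\quad H=\theta^{-j\alpha}(A_0-A_0(0))q_j,\quad S=\theta^{j(1-\alpha)}(S_0+B_0\cdot q_j).
\]
As $|q_j|\le C_1/(1-\theta^\alpha)$, the smallness condition holds for a fixed small $r_0$, and Step 1 provides $l_{j+1}$.

The local energy inequality for $W_j$ gives $\|\nabla_vU_0-q_j\|_{\theta^j/2}\le C\theta^{j\alpha}$. Thus there is a vector $q(z_0)$, with $|q(z_0)|\le C$, such that the quadratic mean of $\nabla_vU-q(z_0)$ on the cylinder of radius $r$ at $z_0$ is at most $Cr^\alpha$ for all small $r$. In particular, $q=\nabla_vU$ almost everywhere. For two points at a small distance $d$, the cylinders of radius $Cd^{1/3}$ share a fixed fraction of their volume. The values of $q$ at these points therefore differ by at most $Cd^{\alpha/3}$.
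\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AZ} F. Anceschi and Y. Zhu. On a spatially inhomogeneous nonlinear Fokker-Planck equation: Cauchy problem and diffusion asymptotics. \emph{Anal. PDE} 17, 2024. arXiv:2102.12795.

\bibitem{BJ} M. Bossy and J.-F. Jabir. Lagrangian stochastic models with specular boundary condition. \emph{J. Funct. Anal.} 268, 2015.

\bibitem{Bo93} F. Bouchut. Existence and uniqueness of a global smooth solution for the Vlasov-Poisson-Fokker-Planck system in three dimensions. \emph{J. Funct. Anal.} 111, 1993.

\bibitem{Bo02} F. Bouchut. Hypoelliptic regularity in kinetic equations. \emph{J. Math. Pures Appl.} 81, 2002.

\bibitem{Caf} L. Caffarelli. Interior a priori estimates for solutions of fully non-linear equations. \emph{Ann. of Math.} 130, 1989.

\bibitem{CSS} S. Cameron, L. Silvestre and S. Snelson. Global a priori estimates for the inhomogeneous Landau equation with moderately soft potentials. \emph{Ann. Inst. H. Poincar\'e C} 35, 2018.

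\bibitem{CM} K.~Carrapatoso and S. Mischler. The Landau equation in a domain. Preprint, 2024.

\bibitem{Cha} P.-H. Chavanis. On the ``coarse-grained'' evolution of collisionless stellar systems. \emph{Mon. Not. R. Astron. Soc.} 300, 1998.

\bibitem{DGO} H. Dong, Y. Guo and Z. Ouyang. The Vlasov-Poisson-Landau system with the specular-reflection boundary condition. \emph{Arch. Ration. Mech. Anal.} 246, 2022.

\bibitem{DGY} H. Dong, Y. Guo and T. Yastrzhembskiy. Kinetic Fokker-Planck and Landau equations with specular reflection boundary condition. \emph{Kinet. Relat. Models} 15, 2022.

\bibitem{GGZ} W. Golding, M. Gualdani and N. Zamponi. Existence of smooth solutions to the Landau-Fermi-Dirac equation with Coulomb potential. \emph{Commun. Math. Sci.} 20, 2022.

\bibitem{GH25} W. Golding and C. Henderson. On hydrodynamic implosions and the Landau-Coulomb equation. Preprint, 2025.

\bibitem{GH26} W. Golding and C. Henderson. Global smooth solutions to the inhomogeneous Landau-Fermi-Dirac equation. arXiv:2608.31071, 2026.

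\bibitem{GIMV} F. Golse, C. Imbert, C. Mouhot and A. Vasseur. Harnack inequality for kinetic Fokker-Planck equations with rough coefficients and application to the Landau equation. \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} 19, 2019. arXiv:1607.08068.

\bibitem{GW} M. Gr\"uter and K.-O. Widman. The Green function for uniformly elliptic equations. \emph{Manuscripta Math.} 37, 1982.

\bibitem{Guo} Y. Guo. The Vlasov-Poisson-Landau system in a periodic box. \emph{J. Amer. Math. Soc.} 25, 2012.

\bibitem{GHJO} Y. Guo, H. J. Hwang, J. W. Jang and Z. Ouyang. The Landau equation with the specular reflection boundary condition. \emph{Arch. Ration. Mech. Anal.} 236, 2020.

\bibitem{HST19} C. Henderson, S. Snelson and A. Tarfulea. Local existence, lower mass bounds, and a new continuation criterion for the Landau equation. \emph{J. Differential Equations} 266, 2019.

\bibitem{HST20} C. Henderson, S. Snelson and A. Tarfulea. Local solutions of the Landau equation with rough, slowly decaying initial data. \emph{Ann. Inst. H. Poincar\'e C} 37, 2020.

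\bibitem{HV} H. J. Hwang and J. J. L. Vel\'azquez. Global existence for the Vlasov-Poisson system in bounded domains. \emph{Arch. Ration. Mech. Anal.} 195, 2010.

\bibitem{KP} B. B. Kadomtsev and O. P. Pogutse. Collisionless relaxation in systems with Coulomb interactions. \emph{Phys. Rev. Lett.} 25, 1970.

\bibitem{LM} J.-L. Lions and E. Magenes. \emph{Non-homogeneous boundary value problems and applications, Vol. I.} Springer, 1972.

\bibitem{LP91} P.-L. Lions and B. Perthame. Propagation of moments and regularity for the 3-dimensional Vlasov-Poisson system. \emph{Invent. Math.} 105, 1991.

\bibitem{LP92} P.-L. Lions and B. Perthame. Lemmes de moments, de moyenne et de dispersion. \emph{C. R. Acad. Sci. Paris S\'er. I} 314, 1992.

\bibitem{Mis} S. Mischler. Kinetic equations with Maxwell boundary conditions. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 43, 2010.

\bibitem{Pfa} K. Pfaffelmoser. Global classical solutions of the Vlasov-Poisson system in three dimensions for general initial data. \emph{J. Differential Equations} 95, 1992.

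\bibitem{Sch} J. Schaeffer. Global existence of smooth solutions to the Vlasov-Poisson system in three dimensions. \emph{Comm. Partial Differential Equations} 16, 1991.

\bibitem{Wang} Z. Wang. Uniform velocity support for the repulsive Vlasov-Poisson system. arXiv:2611.30914, 2026.

\bibitem{Wu} J. Wu. Moment propagation for the Vlasov-Poisson system with gyroscopic forces, velocity diffusion, and specular reflection. arXiv:2610.21745, 2026.

\bibitem{Zhu} Y. Zhu. Regularity of kinetic Fokker-Planck equations in bounded domains. arXiv:2206.04536, 2022.

\end{thebibliography}

\paragraph{Acknowledgment of sources.} The construction of Subsection \ref{sec:corrector} combines the barriers of \cite{BJ} with several earlier ideas. The use of the exclusion principle to propagate polynomial decay is due to Golding and Henderson \cite{GH26}. The separation of slow and fast particles comes from \cite{Pfa,Sch}. The first term of $\Theta$ is a multiplier of Morawetz type, as in the moment lemmas of Lions and Perthame \cite{LP92}, and the multiplier $\nu\cdot v$ is the usual one of trace theory \cite{Mis}.

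\end{document}
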